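\documentclass[a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Rm}{Remark}[section]

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spn}{span}

\title[Spaces of smooth functions]
{Spaces of smooth functions:\\ universality and failure of Grothendieck's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that all finite-dimensional normed spaces are uniformly complemented in $C^k(\T^n)$ if $k\geq 3$ and $n\geq 2$, or if $k=2$ and $n\geq 4$. In this range the dual of $C^k(\T^n)$ therefore has no finite cotype and does not satisfy Grothendieck's theorem. The corresponding Sobolev spaces $W^{k,\infty}$ fail the approximation property and are all isomorphic to one another. The proof transfers a martingale construction to partial derivatives by means of lacunary frequencies.
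\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The spaces $C^k(\T^n)$ and $W^{k,\infty}(\T^n)$, with the norm
\begin{equation}\label{eq:norm}
  \max_{|\alpha|\leq k}\|\partial^\alpha u\|_{L^\infty(\T^n)},\qquad \T^n=\R^n/\Z^n,
\end{equation}
are among the oldest examples of Banach spaces. For $n=1$ they are isomorphic to $C(\T)$ and $L^\infty(\T)$. In several variables this is no longer so, as shown by G.~M.~Henkin \cite{Hen} and S.~V.~Kislyakov \cite{Kis}: if $k\geq1$ and $n\geq2$, then $C^k(\T^n)$ is not even a quotient of a $C(K)$ space. It also has no local unconditional structure. We refer to \cite{PW} for a survey, and to \cite{KMS,Tse} for extensions to general families of differential operators.

These results leave open whether smooth functions obey the basic inequalities of $C(K)$ spaces. Recall that a Banach space has finite cotype exactly when it does not contain the spaces $\ell_\infty^m$ uniformly. It is said to satisfy Grothendieck's theorem if all its operators into $\ell_2$ are $1$-summing. The dual of $C(K)$ has both properties. By a theorem of J.~Bourgain \cite{Bou84}, so does the dual of the disc algebra, although the disc algebra is not a quotient of $C(K)$ either. Bourgain also proved that $C^k(\T^n)$ shares the Dunford--Pettis property with these spaces \cite{BouDP}. The natural next question is whether $C^k(\T^n)^*$ has finite cotype and satisfies Grothendieck's theorem. The cotype question for first order derivatives in the plane was posed in \cite{Bou86}; see \cite{ANN,GG} for its history. To our knowledge, neither question has been answered for any $k\geq2$ and $n\geq2$. The same is true of the approximation problem for $W^{k,\infty}$, and of the dependence of the isomorphic type of $W^{k,\infty}$ on $k$ and $n$. (For isomorphisms between spaces of Lipschitz functions, see \cite{CCD}.)

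We settle these questions for every $k\geq3$ in every dimension $n\geq2$, and for $k=2$ when $n\geq4$. The principal case is that of the plane. Already $C^3(\T^2)$ contains every finite-dimensional space as a well complemented subspace. Here is the precise statement; scalars are real throughout.

\begin{Th}\label{Th:main}
Suppose that
\begin{equation}\label{eq:range}
  k\geq3\ \text{ and }\ n\geq2,\qquad\text{or}\qquad k=2\ \text{ and }\ n\geq4.
\end{equation}
There is a constant $\lambda=\lambda(k,n)$ with the following property. For every finite-dimensional normed space $E$, there are linear maps
$$S:E\longrightarrow C^\infty(\T^n),\qquad T:W^{k,\infty}(\T^n)\longrightarrow E$$
such that $TS=I_E$ and $\|S\|\,\|T\|\leq\lambda$ with respect to the norm \eqref{eq:norm}.
\end{Th}

\begin{Rm}
The conclusion is false for $n=1$, since $C(\T)^*$ has cotype $2$. We make no claim for $k=1$, nor for $k=2$ and $n\in\{2,3\}$.
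\end{Rm}

The answers to the questions above are contained in two corollaries.

\begin{Cor}\label{Cor:cotype}
Assume \eqref{eq:range}. Then $C^k(\T^n)^*$ has no finite cotype. Each of the spaces $C^k(\T^n)$ and $C^k(\T^n)^*$ admits a bounded operator into $\ell_2$ which is not $2$-summing. In particular, $C^k(\T^n)^*$ does not satisfy Grothendieck's theorem.
\end{Cor}

\begin{proof}
Restrict $T$ to $C^k(\T^n)$ and take adjoints. Thus the identity of every finite-dimensional space factors with constant $\lambda$ through both spaces. The choice $\ell_\infty^m$ gives the first claim. If all operators from one of the two spaces into $\ell_2$ were $2$-summing, the closed graph theorem would give a bound for the $2$-summing norm of the identity of $\ell_2^m$ independent of $m$. But this norm is $\sqrt m$.
\end{proof}

Let $(E_m)$ be a sequence of finite-dimensional spaces which is dense for the Banach--Mazur distance in each dimension, with every term repeated infinitely often. Put $C_\infty=(\sum_m E_m)_{\ell_\infty}$. W.~B.~Johnson \cite{Joh} proved that the dual of any separable Banach space is isomorphic to a complemented subspace of $C_\infty$. In view of P.~Enflo's example \cite{Enf}, it follows that $C_\infty$ fails the approximation property.

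\begin{Cor}\label{Cor:iso}
Assume \eqref{eq:range}, and let $U\subset\R^n$ be open and nonempty. Then $W^{k,\infty}(U)$ is isomorphic to $C_\infty$. Hence it fails the approximation property, it contains a complemented copy of the dual of every separable Banach space, and its isomorphic type does not depend on $k$, $n$ or $U$.
\end{Cor}

\begin{proof}
The space $W^{k,\infty}(U)$ is a weak$^*$ closed subspace of a finite power of $L^\infty(U)$. It is thus the dual of a separable space, and embeds complementably in $C_\infty$. Since $C_\infty\simeq\ell_\infty(C_\infty)$, the decomposition method of A.~Pe{\l}czy\'nski \cite{Pel} reduces the claim to embedding $C_\infty$ complementably in $W^{k,\infty}(U)$. By Theorem~\ref{Th:main}, it suffices to do this for $\ell_\infty(W^{k,\infty}(\T^n))$.

Choose disjoint cubes $Q_m=x_m+r_m(0,2)^n\subset U$ with $r_m\leq1$, and a function $\zeta\in C_c^\infty((0,2)^n)$ with $\sum_{z\in\Z^n}\zeta(\cdot+z)^2=1$. The map
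$$(v_m)\longmapsto\sum_m r_m^k\,(\zeta v_m)\Big(\frac{\cdot-x_m}{r_m}\Big)$$
is bounded from $\ell_\infty(W^{k,\infty}(\T^n))$ to $W^{k,\infty}(U)$. Given $f\in W^{k,\infty}(U)$, let $P_m$ be the Taylor polynomial of order $k-1$ of $f|_{Q_m}$ at the corner $x_m$. The functions $f_m=r_m^{-k}(f-P_m)(x_m+r_m\,\cdot)$ have norm at most $C\|f\|$ in $W^{k,\infty}((0,2)^n)$. Sending $f$ to the sequence of periodizations of $\zeta f_m$ gives a bounded left inverse.
\end{proof}

Our method comes from the work of A.~J.~Castro and T.~P.~Hyt\"onen \cite{CH} on the necessity of UMD for estimates between partial derivatives, which builds on Bourgain \cite{Bou83} and on S.~Geiss, S.~Montgomery-Smith and E.~Saksman \cite{GMS}. It rests on two observations. First, oscillations at rapidly increasing frequencies behave like independent variables, and a homogeneous differential operator sees only the fastest of them. Second, on a plane wave $w(b\cdot t)$ such an operator acts through the value of its symbol at $b$. Together they allow one to realize martingales as partial derivatives.

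We use this to impose differential equations on $W^{k,\infty}$. Suppose that a density $\rho\geq0$ solves a homogeneous equation $p(\partial)\rho=0$ of order $k$. Then the averages of $p(\partial)v$ against products of lacunary dilates of $\rho$ behave like a bounded martingale. Its increments are small at most scales, so at most scales $v$ behaves as if $p(\partial)v$ were constant on $\{\rho>0\}$. In consequence, it is enough to construct a projection on the solutions of $p(\partial)v=0$ in $\{\rho>0\}$. For $p(\partial)=\partial_1\partial_2(\partial_1-\partial_2)$, these solutions can encode an arbitrary finite-dimensional norm.

Section~\ref{sec:transf} contains the transference argument. In Section~\ref{sec:proofTh} we construct the equations and prove Theorem~\ref{Th:main}.

\section{Transference results for partial derivatives}\label{sec:transf}

Let $V$ be the space of real vectors indexed by the multi-indices $\alpha\in\N^n$ with $|\alpha|=k$. We write $\nabla^kv=(\partial^\alpha v)_{|\alpha|=k}$ and $\xi^{(k)}=(\xi^\alpha)_{|\alpha|=k}$. A vector $p\in V$ is identified with the polynomial $p(\xi)=p\cdot\xi^{(k)}$, so that $p(\partial)v=p\cdot\nabla^kv$. For $V$-valued functions we use the dual pair of norms
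$$\|F\|_\infty=\max_\alpha\|F_\alpha\|_{L^\infty},\qquad \|h\|_1=\sum_\alpha\|h_\alpha\|_{L^1}.$$
Let $W$ be $W^{k,\infty}(\T^n)$ modulo constants, with $\|v\|=\|\nabla^kv\|_\infty$. On functions of mean zero this norm is equivalent to \eqref{eq:norm}, so we may prove Theorem~\ref{Th:main} for $W$. For $h\in L^1(\T^n,V)$ we set
$$\|h\|_*=\sup\Big\{\Big|\int_{\T^n}h\cdot\nabla^kv\Big|:\ v\in W,\ \|v\|\leq1\Big\}\leq\|h\|_1.$$
We call $\sigma\in C^\infty(\T^n,V)$ a \emph{null field} if $\int\sigma=0$ and $\|\sigma\|_*=0$. Equivalently, $\widehat\sigma(0)=0$ and $\widehat\sigma(s)\cdot s^{(k)}=0$ for all $s\in\Z^n$. Integration by parts gives the following examples, for smooth $\varrho$ and $p\in V$:
\begin{equation}\label{eq:null}
  \int_{\T^n}\varrho=1,\quad p(\partial)\varrho=0\qquad\Longrightarrow\qquad(\varrho-1)p\ \text{ is a null field}.
\end{equation}

For a function $f$ of $(t_1,\dots,t_r)\in(\T^n)^r$ and a positive integer $M$, we write
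$$\widetilde f(x)=f(Mx,M^2x,\dots,M^rx),\qquad x\in\T^n.$$
Limits are taken as $M\to\infty$, with everything else fixed. The first two lemmas are the form in which we need the transference of \cite{Bou83} and \cite[Section 2]{CH}.

\begin{Lem}\label{Lem:indep}
If $f$ is continuous on $(\T^n)^r$, then $\int\widetilde f\to\int f$. If $g$ is a smooth function of $t_1,\dots,t_\nu$ only, then
$$\big\|M^{-k\nu}\nabla^k\widetilde g-\widetilde{\nabla^k_{t_\nu}g}\big\|_\infty\longrightarrow0.$$
\end{Lem}

\begin{proof}
By uniform approximation, it is enough to check the first claim on characters. There it holds because $\sum_\nu M^\nu s_\nu\neq0$ for large $M$ unless all $s_\nu\in\Z^n$ vanish. For the second claim, expand $M^{-k\nu}\nabla^k\widetilde g$ by the chain rule. Each term containing a derivative in one of $t_1,\dots,t_{\nu-1}$ is $O(1/M)$.
\end{proof}

\begin{Lem}\label{Lem:null}
Let $h=\Phi(t_1,\dots,t_{\nu-1})\sigma(t_\nu)$, where $\Phi$ is a smooth scalar function and $\sigma$ is a null field. Then $\|\widetilde h\|_*\to0$.
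\end{Lem}

\begin{proof}
The Fourier series of $h$ converges absolutely. By dominated convergence, it suffices to consider one of its terms. Up to a constant, its contribution to $\widetilde h$ is $e^{2\pi i\xi\cdot x}\,\widehat\sigma(s)$, where $s\neq0$ and $\xi=\sum_{\mu<\nu}M^\mu s_\mu+M^\nu s$. Since $(2\pi)^k|\xi^\alpha\widehat v(-\xi)|\leq\|v\|$ for $|\alpha|=k$, we have for large $M$
$$\Big|\int_{\T^n}e^{2\pi i\xi\cdot x}\,\widehat\sigma(s)\cdot\nabla^kv(x)\,dx\Big|
 =(2\pi)^k|\widehat\sigma(s)\cdot\xi^{(k)}|\,|\widehat v(-\xi)|
 \leq\frac{|\widehat\sigma(s)\cdot\xi^{(k)}|}{\max_{|\alpha|=k}|\xi^\alpha|}\,\|v\|.$$
The last quotient is continuous for $\xi\neq0$, homogeneous of degree zero, and vanishes at $\xi=s$. It tends to zero because $M^{-\nu}\xi\to s$.
\end{proof}

For the rest of this section we fix a linear subspace $\Pi\subset V$, a smooth probability density $\rho$ on $\T^n$, and vectors $b_1,\dots,b_q\in\Z^n$. We assume that $b_1^{(k)},\dots,b_q^{(k)}$ are linearly independent and that
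\begin{equation}\label{eq:data}
  p(\partial)\rho=0\quad\text{and}\quad p(b_1)=\dots=p(b_q)=0,\qquad p\in\Pi.
\end{equation}
We put $\Omega=\{\rho>0\}$ and
$$Z=\{v\in W:\ p(\partial)v=0\text{ a.e. in }\Omega\text{ for every }p\in\Pi\}.$$

\begin{Lem}\label{Lem:HB}
Let $K>0$, and let $h\in C^\infty(\T^n,V)$ have mean zero and satisfy $|\int h\cdot\nabla^kv|\leq K\|v\|$ for all $v\in Z$. Then
$$h=g+\sigma+\rho f,$$
where $g$ is smooth with $\|g\|_1\leq4K$, $\sigma$ is a null field, and $f\in C^\infty(\T^n,\Pi)$ satisfies $\int\rho f=0$.
\end{Lem}

\begin{proof}
Let $\mathcal N\subset L^1(\T^n,V)$ consist of the sums $c+\sigma_0+j$, where $c\in V$ is constant, $\sigma_0$ is a null field, and $j\in C_c^\infty(\Omega,\Pi)$. Suppose that $F\in L^\infty(\T^n,V)$ annihilates $\mathcal N$. Testing against constants and trigonometric null fields, we see that $\widehat F(0)=0$ and that $\widehat F(s)$ is a multiple of $s^{(k)}$ for $s\neq0$. Hence $F=\nabla^kv$ for some $v\in W$. Testing against the fields $j$ shows that $v\in Z$.

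By the Hahn--Banach theorem, the distance from $h$ to $\mathcal N$ is therefore at most $K$. Write $h=g_0+c+\sigma_0+j$ with $\|g_0\|_1\leq2K$; the function $g_0$ is automatically smooth. With $p=\int j\in\Pi$, define
$$g=g_0+c+p,\qquad\sigma=\sigma_0+(\rho-1)p,\qquad f=j/\rho-p,$$
where $j/\rho$ is extended by zero outside $\Omega$. Then $h=g+\sigma+\rho f$ and $\int\rho f=0$, and $\sigma$ is a null field by \eqref{eq:null}. Finally, $\int h=0$ gives $c+p=-\int g_0$, whence $\|g\|_1\leq4K$.
\end{proof}

We come to the main result of this section. Note that no bound is assumed for $T_0$ outside $Z$, and that the constant in the conclusion does not depend on $\rho$.

\begin{Prop}\label{Prop:transf}
Let $E$ be a finite-dimensional normed space and $S_0:E\to C^\infty(\T^n)$ a linear map. Let $T_0v=\int v\Psi$, where $\Psi\in C^\infty(\T^n,E)$ has mean zero. Suppose that $T_0S_0=I_E$ and that
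\begin{itemize}
\item[$(i)$] $\|S_0a\|\leq K_1\|a\|$ for all $a\in E$;
\item[$(ii)$] there is an open set $O\supset\overline\Omega$ such that $\nabla^kS_0a(t)\in\spn\{b_1^{(k)},\dots,b_q^{(k)}\}$ for all $t\in O$ and $a\in E$;
\item[$(iii)$] $\|T_0v\|\leq K_2\|v\|$ for all $v\in Z$.
\end{itemize}
Then there are linear maps $S:E\to C^\infty(\T^n)$ and $T:W\to E$ with $TS=I_E$ and $\|S\|\,\|T\|\leq CK_1K_2$, where $C$ depends only on $k$ and $b_1,\dots,b_q$.
\end{Prop}

\begin{proof}
For $y\in E^*$, solve the elliptic equation $(-1)^k\sum_{|\alpha|=k}\partial^{2\alpha}\varphi_y=\langle y,\Psi\rangle$ on $\T^n$, and let $h_y=\nabla^k\varphi_y$. This field is smooth, has mean zero, depends linearly on $y$, and satisfies
$$\int h_y\cdot\nabla^kv=\langle y,T_0v\rangle,\qquad v\in W.$$

We first use plane waves to remove the part of $\nabla^kS_0a$ that remains on $O$. Fix $w\in C^\infty(\T)$ whose $k$th derivative $w^{(k)}$ equals $1$ on $[-1/4,1/4]$. Fix also a smooth probability density $\eta$ on $\T$ supported in $[-1/8,1/8]$, and linear functionals $\gamma_i$ on $V$ with $\gamma_i(b_j^{(k)})=\delta_{ij}$. Put $c_i(a,t)=\gamma_i(\nabla^kS_0a(t))$. For a block of variables $\tau=(t_0,\dots,t_q)\in(\T^n)^{q+1}$, let
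\begin{align*}
  D_a(\tau)&=\nabla^kS_0a(t_0)-\sum_{i=1}^qc_i(a,t_0)\,w^{(k)}(b_i\cdot t_i)\,b_i^{(k)},\\
  R(\tau)&=\rho(t_0)\prod_{i=1}^q\eta(b_i\cdot t_i).
\end{align*}
Then $R$ is a probability density. Since $w^{(k)}$ has mean zero,
\begin{equation}\label{eq:block}
  \|D_a\|_\infty\leq CK_1\|a\|,\qquad\int D_a=0,\qquad\int h_y(t_0)\cdot D_a(\tau)\,d\tau=\langle y,a\rangle.
\end{equation}
By $(ii)$, $D_a(\tau)=0$ whenever $t_0\in O$ and $b_i\cdot t_i\in(-1/4,1/4)$ modulo $1$ for $i=1,\dots,q$. These conditions define a neighbourhood of $\supp R$. So there is a smooth function $\chi$ of $\tau$ with
\begin{equation}\label{eq:chi}
  0\leq\chi\leq1,\qquad\chi R=R,\qquad\chi D_a=0\quad\text{for all }a\in E.
\end{equation}

Next we form two martingales. Take $N$ blocks $\tau_\ell=(t_{\ell,0},\dots,t_{\ell,q})$, $\ell=1,\dots,N$. We order the variables lexicographically, so that $t_{\ell,i}$ is in position $\nu(\ell,i)=(\ell-1)(q+1)+i+1$. With $X_\ell=\prod_{j<\ell}\chi(\tau_j)$ and $R_\ell=\prod_{j<\ell}R(\tau_j)$, define
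$$F_a=\sum_{\ell=1}^NX_\ell\,D_a(\tau_\ell),\qquad H_y=\frac1N\sum_{\ell=1}^NR_\ell\,h_y(t_{\ell,0}).$$
If $D_a(\tau_\ell)\neq0$, then $\chi(\tau_\ell)=0$ and all later terms of $F_a$ vanish. At each point at most one term is thus nonzero, and
\begin{equation}\label{eq:Fbound}
  \|F_a\|_\infty\leq CK_1\|a\|.
\end{equation}
The $\ell$th terms of $F_a$ and $H_y$ depend only on $\tau_1,\dots,\tau_\ell$ and have mean zero in $\tau_\ell$. Terms with different indices are therefore orthogonal. As $X_\ell R_\ell=R_\ell$ by \eqref{eq:chi}, we obtain from \eqref{eq:block} that
\begin{equation}\label{eq:pairing}
  \int H_y\cdot F_a=\langle y,a\rangle.
\end{equation}

We now return to $\T^n$. Let
$$u_{\ell,0}=X_\ell\,S_0a(t_{\ell,0}),\qquad u_{\ell,i}=-X_\ell\,c_i(a,t_{\ell,0})\,w(b_i\cdot t_{\ell,i}),\quad i=1,\dots,q.$$
The function $u_{\ell,i}$ does not depend on the variables after $t_{\ell,i}$, and $F_a=\sum_{\ell,i}\nabla^k_{t_{\ell,i}}u_{\ell,i}$. Define linear maps $S_M:E\to C^\infty(\T^n)$ and $T_M:W\to E$ by
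$$S_Ma=\sum_{\ell=1}^N\sum_{i=0}^qM^{-k\nu(\ell,i)}\,\widetilde{u_{\ell,i}},\qquad\langle y,T_Mv\rangle=\int_{\T^n}\widetilde{H_y}\cdot\nabla^kv.$$
Lemma~\ref{Lem:indep} gives $\|\nabla^kS_Ma-\widetilde{F_a}\|_\infty\to0$ and $\int\widetilde{H_y}\cdot\widetilde{F_a}\to\int H_y\cdot F_a$. Since $E$ is finite-dimensional, \eqref{eq:Fbound} and \eqref{eq:pairing} show that, for each fixed $N$,
\begin{equation}\label{eq:SM}
  \limsup_{M\to\infty}\|S_M\|\leq CK_1,\qquad T_MS_M\longrightarrow I_E.
\end{equation}

It remains to bound $T_M$. We claim that for every $y\in E^*$ of norm one there is a constant $C_y$, independent of $N$, such that
\begin{equation}\label{eq:goal}
  \limsup_{M\to\infty}\|\widetilde{H_y}\|_*\leq4K_2+C_yN^{-1/2}.
\end{equation}
By $(iii)$, we can write $h_y=g+\sigma+\rho f$ as in Lemma~\ref{Lem:HB}, with $K=K_2$. Then $H_y=G_1+G_2+G_3+G_4$, where
\begin{align*}
  G_1&=\frac1N\sum_{\ell=1}^NR_\ell\,g(t_{\ell,0}),&
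  G_2&=\frac1N\sum_{\ell=1}^NR_\ell\,\sigma(t_{\ell,0}),\\
  G_3&=\frac1N\sum_{\ell=1}^N\big(R_\ell\,\rho(t_{\ell,0})-R_{N+1}\big)f(t_{\ell,0}),&
  G_4&=R_{N+1}\,\frac1N\sum_{\ell=1}^Nf(t_{\ell,0}).
\end{align*}
By Lemma~\ref{Lem:indep}, $\|\widetilde{G_1}\|_1\to\|G_1\|_1\leq\|g\|_1\leq4K_2$. By Lemma~\ref{Lem:null}, $\|\widetilde{G_2}\|_*\to0$.

To treat $G_3$, denote the variables in their order by $t_1,\dots,t_r$. Then $R_{N+1}=\prod_{\nu=1}^r\varrho_\nu(t_\nu)$, where each $\varrho_\nu$ is either $\rho$ or one of the functions $t\mapsto\eta(b_i\cdot t)$. By \eqref{eq:data}, $p(\partial)\varrho_\nu=0$ for all $p\in\Pi$. Telescoping gives
$$R_{N+1}-R_\ell\,\rho(t_{\ell,0})=\sum_{\nu>\nu(\ell,0)}\Big(\prod_{\mu<\nu}\varrho_\mu(t_\mu)\Big)\big(\varrho_\nu(t_\nu)-1\big).$$
Expanding $f$ in a basis of $\Pi$, we see that $G_3$ is a finite sum of terms
$$\Phi(t_1,\dots,t_{\nu-1})\big(\varrho_\nu(t_\nu)-1\big)p,\qquad p\in\Pi,$$
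with $\Phi$ smooth. Hence $\|\widetilde{G_3}\|_*\to0$ by \eqref{eq:null} and Lemma~\ref{Lem:null}.

Finally, with respect to the probability density $R_{N+1}$, the random vectors $f(t_{\ell,0})$ are independent and have mean $\int\rho f=0$. The Cauchy--Schwarz inequality yields
$$\lim_{M\to\infty}\|\widetilde{G_4}\|_1=\|G_4\|_1\leq N^{-1/2}\sum_\alpha\|f_\alpha\|_{L^\infty}.$$
This proves \eqref{eq:goal}.

Choose a finite set $Y$ of unit vectors of $E^*$ such that $\|a\|\leq2\max_{y\in Y}|\langle y,a\rangle|$ for all $a\in E$. Fix $N$ so that $C_yN^{-1/2}<K_2$ for all $y\in Y$. By \eqref{eq:goal}, $\|T_M\|\leq10K_2$ for large $M$. In view of \eqref{eq:SM}, the maps $T=T_M$ and $S=S_M(T_MS_M)^{-1}$ have the required properties once $M$ is large enough.
\end{proof}

\section{Proof of Theorem~\ref{Th:main}}\label{sec:proofTh}

We begin with three discrete descriptions of a finite-dimensional space. Write $E=(\R^m,\|\cdot\|)$, and let $\|\cdot\|'$ be the dual norm. Put
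$$\kappa=\sum_{i=1}^m\|e_i\|',\qquad J=\{z\in\Z^m:\ \|z\|'\leq4\kappa\}.$$
If $y$ is a unit functional norming $a$, then $3\kappa y$ is within distance $\kappa$ of a point of $\Z^m$, which must lie in $J$. Therefore
\begin{equation}\label{eq:norming}
  2\kappa\|a\|\leq\max_{z\in J}|z\cdot a|\leq4\kappa\|a\|,\qquad a\in E.
\end{equation}

\begin{Lem}\label{Lem:triples}
The space $E$ is $2$-isomorphic to the subspace of $\ell_\infty(J)$ defined by the equations
\begin{equation}\label{eq:triples}
  s_z+s_{z'}+s_{z''}=0,\qquad z,z',z''\in J,\quad z+z'+z''=0,
\end{equation}
where $z,z',z''$ need not be distinct.
\end{Lem}

\begin{proof}
By \eqref{eq:norming}, we only need to show that every solution has the form $s_z=z\cdot a$. The equations give $s_0=0$, $s_{-z}=-s_z$, and $s_{z'+z''}=s_{z'}+s_{z''}$ whenever $z',z'',z'+z''\in J$. Let $a_i=s_{e_i}$, and argue by induction on $\sum_i|z_i|$. If this sum is at least $2$, then $z=z'+z''$ with nonzero $z',z''\in\Z^m$ whose coordinates differ from those of $z/2$ by at most $1/2$. Both vectors belong to $J$ and have a smaller sum.
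\end{proof}

Let $b_1=(1,0)$, $b_2=(0,1)$ and $b_3=(1,1)$. By a \emph{line of type $i$} we mean a set $\{x\in\R^2:b_i\cdot x=c\}$. Given finite sets $A_1,A_2,A_3\subset\Z$, let
\begin{equation}\label{eq:Gamma}
  \Gamma=\{z\in\Z^2:\ b_i\cdot z\in A_i\text{ for }i=1,2,3\}.
\end{equation}
We denote by $\mathcal L(\Gamma)\subset\ell_\infty(\Gamma)$ the space of functions whose sum over every line of each of the three types is zero. The ability of three families of line sums to encode general systems is familiar from discrete tomography and from the theory of transportation polytopes; see \cite{GGP,DO}. We need a version which controls the norm.

\begin{Lem}\label{Lem:lines}
The space $E$ is $2$-isomorphic to $\mathcal L(\Gamma)$ for some set $\Gamma$ of the form \eqref{eq:Gamma} having at most three points on every line of each of the three types.
\end{Lem}

\begin{proof}
Number the occurrences of the unknown $s_z$ in the system \eqref{eq:triples}, with multiplicity, by $l=1,\dots,q_z$. Let $e(z,l)$ be the equation containing the $l$th occurrence. For each sign $\eps=\pm$, each $z\in J$ and each equation $e$, choose blocks of consecutive integers
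$$\{c_z^\eps,\dots,c_z^\eps+q_z\},\qquad\{d_e^\eps,d_e^\eps+1\},$$
all pairwise disjoint. With the notation $[c,t]=\delta_{c+t}-\delta_c$, consider the following measures on $\Z$:
$$\omega_{z,l}^\eps=\eps\big([c_z^\eps+l-1,1]-[d_{e(z,l)}^\eps,1]\big),\qquad\omega_z=[c_z^-,q_z]-[c_z^+,q_z].$$
No integer belongs to the supports of more than three of them.

We determine when a combination $\sum s_{z,l}^\eps\,\omega_{z,l}^\eps+\sum s_z\,\omega_z$ vanishes. Its restriction to the block starting at $c_z^\eps$ is
$$\eps\sum_{l=1}^{q_z}(s_{z,l}^\eps-s_z)[c_z^\eps+l-1,1],$$
which is zero if and only if $s_{z,l}^\eps=s_z$ for all $l$. Given these equalities, vanishing on the block starting at $d_e^\eps$ is exactly the equation $e$. Relabel all our measures as $\omega_1,\dots,\omega_I$. By Lemma~\ref{Lem:triples}, $E$ is $2$-isomorphic to
\begin{equation}\label{eq:relations}
  \Big\{a\in\ell_\infty^I:\ \sum_{j=1}^Ia_j\omega_j=0\Big\}.
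\end{equation}

Each $\omega_j$ has the form $[c_j',t_j]-[c_j,t_j]$ and is supported on four distinct points. For a large integer $B$, let
$$\mu_j=(\delta_{c_j'+jB}-\delta_{c_j+jB})\otimes(\delta_{t_j-jB}-\delta_{-jB}).$$
This measure has masses $\pm1$ at the corners of a rectangle, and its image under $(x_1,x_2)\mapsto x_1+x_2$ is $\omega_j$. Let $A_1$ and $A_2$ be the sets of first and second coordinates of all the corners, and let $A_3=\bigcup_j\supp\omega_j$.

If $B$ is large, corners of different rectangles have different first coordinates and different second coordinates. Moreover, a first coordinate from the $j$th rectangle and a second coordinate from the $j'$th add up to $(j-j')B+O(1)$, which is outside $A_3$ unless $j=j'$. Thus $\Gamma$ is precisely the set of corners, and the assertion about the number of points on a line follows. The functions on $\Gamma$ with zero sums on the lines of types $1$ and $2$ are the combinations $\sum_ja_j\mu_j$. Such a function has norm $\max_j|a_j|$, and its sums on the lines of type $3$ vanish if and only if $\sum_ja_j\omega_j=0$. So $\mathcal L(\Gamma)$ is isometric to \eqref{eq:relations}.
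\end{proof}

The third description is needed only for $k=2$. It is a finite form of a result of J.~Lindenstrauss \cite{Lin}. As usual, $\Lip_0(\mathcal M)$ is the space of functions on a metric space $\mathcal M$ which vanish at a base point, normed by the Lipschitz constant.

\begin{Lem}\label{Lem:Lip}
The identity of $E$ factors with constant at most $4$ through $\Lip_0(\mathcal M)$ for some finite metric space $\mathcal M$.
\end{Lem}

\begin{proof}
Take $\mathcal M=\{0,\dots,L\}^m$ with the metric given by $\|\cdot\|'$, and send $a$ to the function $z\mapsto z\cdot a$. This map has norm at most one. A left inverse $Q$ is obtained by letting $(Q\phi)_i$ be the average of $\phi(x+e_i)-\phi(x)$ over $x\in\{0,\dots,L-1\}^m$.

Let $\phi$ be $1$-Lipschitz, and extend it to a $1$-Lipschitz function on $\Z^m$. For $z\in J$, write $\phi(x+z)-\phi(x)$ as a sum of increments along a fixed lattice path. Its average over $x$ then differs from $z\cdot Q\phi$ by $O(1/L)$, uniformly in $\phi$. For large $L$ we get $|z\cdot Q\phi|\leq8\kappa$ for all $z\in J$, and \eqref{eq:norming} gives $\|Q\phi\|\leq4$.
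\end{proof}

The functions on $\T^n$ that depend only on some of the coordinates are contractively complemented, by averaging over the others. It is therefore enough to prove Theorem~\ref{Th:main} for $k\geq3$, $n=2$, and for $k=2$, $n=4$. Below, $C$ denotes constants depending only on $k$.

\begin{proof}[Proof of Theorem~\ref{Th:main} for $k\geq3$, $n=2$]
By Lemma~\ref{Lem:lines}, we may assume that $E=\mathcal L(\Gamma)$. The operators
$$\mathcal D_1=\partial_2,\qquad\mathcal D_2=\partial_1,\qquad\mathcal D_3=\partial_1-\partial_2$$
differentiate along the lines of types $1$, $2$ and $3$. Let $P=\mathcal D_1\mathcal D_2\mathcal D_3$. Consider the hexagon
$$\mathcal H=\{x\in\R^2:\ |b_i\cdot x|\leq1/10\text{ for }i=1,2,3\},$$
and fix a smooth function $\phi$ of integral one with compact support in its interior. For $a\in\mathcal L(\Gamma)$, the function
$$f_a=\sum_{z\in\Gamma}a_z\,\phi(\cdot-z)$$
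has zero integral over every line of each of the three types.

We first solve $Pu_a=f_a$. If $g\in C_c^\infty(\R^2)$ has zero integrals on the lines of type $i$, then $g=\mathcal D_ig_1$ for a unique $g_1\in C_c^\infty(\R^2)$. If $g$ also has zero integrals on the lines of type $j\neq i$, then so does $g_1$. Indeed, the integral of $g_1$ over $\{b_j\cdot x=c\}$ is a compactly supported function of $c$ with zero derivative. Applying this three times, we find a solution $u_a\in C_c^\infty(\R^2)$ depending linearly on $a$.

Let $\{i,j,l\}=\{1,2,3\}$ and $|\beta|=k-2$. The function $\partial^\beta\mathcal D_j\mathcal D_lu_a$ is the compactly supported primitive of $\partial^\beta f_a$ along the lines of type $i$. Each of these lines meets at most three of the hexagons $z+\mathcal H$, $z\in\Gamma$, so the primitive is bounded by $C\|a\|$. The three products $\mathcal D_j\mathcal D_l$ span all homogeneous operators of order two. Hence
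\begin{equation}\label{eq:ua}
  \|\nabla^ku_a\|_\infty\leq C\|a\|.
\end{equation}

Choose an integer $L$ so large that $A_1,A_2,A_3\subset(-L/4,L/4)$, and that $\Gamma+[-1,1]^2$ and the supports of all $u_a$ lie in $(-L/2,L/2)^2$. From now on we work on the torus $\R^2/L\Z^2$. Proposition~\ref{Prop:transf} applies there with the same constant, since $v\mapsto L^{-k}v(L\,\cdot)$ preserves $\|\nabla^kv\|_\infty$.

Let $\Pi$ be the space of homogeneous polynomials of degree $k$ divisible by $\xi_1\xi_2(\xi_1-\xi_2)$. Take smooth $L$-periodic functions $\theta_i\geq0$ whose zero sets are exactly $A_i+[-1/10,1/10]+L\Z$, and let
$$\rho(x)=\theta_1(b_1\cdot x)+\theta_2(b_2\cdot x)+\theta_3(b_3\cdot x),$$
normalized to have mean one. Then $P\rho=0$, so \eqref{eq:data} holds; the vectors $b_i^{(k)}$ are clearly independent. By \eqref{eq:Gamma} and the choice of $L$, the zero set of $\rho$ is $\Gamma+\mathcal H$. Thus $\Omega$ is the complement of finitely many disjoint closed hexagons. In particular, it is connected.

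Let $S_0a$ be the periodization of $u_a$. Condition $(i)$ of Proposition~\ref{Prop:transf} is \eqref{eq:ua}. For $(ii)$, let $O$ be the complement of $\Gamma+\supp\phi$. There $PS_0a=0$, so $\nabla^kS_0a$ takes its values in $\Pi^\perp$. This space has dimension $(k+1)-(k-2)=3$, and is therefore spanned by $b_1^{(k)},b_2^{(k)},b_3^{(k)}$.

To define $T_0$, fix $\psi\in C_c^\infty((-1/2,1/2)^2)$ equal to $1$ on $\mathcal H$, and any linear projection $Q$ of $\R^\Gamma$ onto $\mathcal L(\Gamma)$. Integrating with respect to Lebesgue measure, put
$$m_z(v)=\int\psi(x-z)\,Pv(x)\,dx,\qquad T_0v=Q\big((m_z(v))_{z\in\Gamma}\big).$$
An integration by parts shows that $T_0$ has the form required in Proposition~\ref{Prop:transf}. Also $m_z(S_0a)=a_z$, so that $T_0S_0=I_E$.

We finally verify $(iii)$. Let $v\in Z$ and $g=Pv\in W^{k-3,\infty}$. By the definition of $Z$, all derivatives of $g$ of order $k-3$ vanish on $\Omega$. Suppose that this is true of the derivatives of some order $j\geq1$, and let $|\beta|=j-1$. As $\Omega$ is connected, $\partial^\beta g$ is constant on $\Omega$. The constant is zero, because
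$$\int\rho\,\partial^\beta g=\pm\int v\,\partial^\beta P\rho=0.$$
By descending induction, $g=0$ on $\Omega$. Every point of the torus is within distance $1$ of $\Omega$, and the derivatives of $g$ of order $k-3$ are bounded by $2\|v\|$. Taylor's formula, which is not needed if $k=3$, gives $\|g\|_{L^\infty}\leq C\|v\|$. Consequently
$$m_z(v)=\int_{z+\mathcal H}g,\qquad|m_z(v)|\leq C\|v\|.$$
Now fix $i$ and $c\in A_i$. Choose a smooth $L$-periodic function $\theta$ which equals $1$ on $c+[-1/10,1/10]$ and vanishes on $c'+[-1/10,1/10]$ for every other $c'\in A_i$. Since $P$ annihilates $\theta(b_i\cdot x)$,
$$\sum_{z\in\Gamma,\ b_i\cdot z=c}m_z(v)=\int\theta(b_i\cdot x)\,Pv(x)\,dx=0.$$
So the vector $(m_z(v))_{z\in\Gamma}$ already belongs to $\mathcal L(\Gamma)$, and $Q$ leaves it unchanged. We conclude that $\|T_0v\|\leq C\|v\|$ for $v\in Z$.

All hypotheses of Proposition~\ref{Prop:transf} hold with constants depending only on $k$, and the theorem follows in this case.
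\end{proof}

For $k=2$ we draw a metric space in $\R^3$, with curves for its points and short gaps for its distances. This device is borrowed from A.~Andoni, A.~Naor and O.~Neiman \cite{ANN}, who used curves in $\R^3$ along which transport is almost free to embed snowflakes into Wasserstein spaces.

\begin{proof}[Proof of Theorem~\ref{Th:main} for $k=2$, $n=4$]
By Lemma~\ref{Lem:Lip}, we may assume that $E=\Lip_0(\mathcal M)$, where $(\mathcal M,d)$ is finite and has base point $o$. After rescaling, $d(i,j)\geq1$ for $i\neq j$.

Choose points $y_i\in(1/3,2/3)^3$, $i\in\mathcal M$, in general position, so that the segments $[y_i,y_j]$ meet only at common endpoints. For a small $\delta>0$, remove from each segment its central open interval of length $3\delta\sqrt{d(i,j)}$. What remains is a union of connected stars $\Sigma_i\ni y_i$. If $\delta$ is small enough, the distance between $\Sigma_i$ and $\Sigma_j$ is exactly $3\delta\sqrt{d(i,j)}$. We also require that $\delta<1/20$ and $\delta^2\max d\leq1$. Write $\Sigma_i(r)$ for the open $r$-neighbourhood of $\Sigma_i$. The sets $\Sigma_i(\delta)$ and $\Sigma_j(\delta)$ are then at distance at least $\delta\sqrt{d(i,j)}$.

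Given $a\in E$, let $w=\delta^2a(i)$ on $\overline{\Sigma_i(\delta)}$. On the union of these sets,
$$|w(x)|\leq\|a\|,\qquad|w(x)-w(y)|\leq\|a\|\,|x-y|^2.$$
We apply Whitney's extension theorem \cite[Chapter VI, Theorem 4]{Ste} to the jet $(w,0)$. It provides an extension in $W^{2,\infty}(\R^3)$ of norm at most $C\|a\|$, linear in $a$, where $C$ does not depend on the closed set. Multiply this extension by a fixed smooth cutoff which is supported in $(1/8,7/8)^3$ and equals $1$ on $[1/4,3/4]^3$. Then convolve with a smooth probability density supported in the ball of radius $\delta/4$, and periodize. We obtain $w_a\in C^\infty(\T^3)$, linear in $a$, such that
$$\|w_a\|_{W^{2,\infty}(\T^3)}\leq C\|a\|,\qquad w_a=\delta^2a(i)\ \text{ on }\Sigma_i(3\delta/4).$$

Write $x=(x',x_4)\in\T^3\times\T$. Let $\Pi=\spn\{\xi_1\xi_4,\xi_2\xi_4,\xi_3\xi_4\}$, and take this time $q=1$ and $b_1=(0,0,0,1)$. Let $\rho=\rho(x')$ be a smooth probability density which is positive exactly on $\Omega'=\bigcup_i\Sigma_i(\delta/2)$. Then \eqref{eq:data} holds. Choose smooth probability densities $\psi_i$ supported in $\Sigma_i(\delta/2)$, and define
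\begin{gather*}
  S_0a(x)=w_a(x')\cos2\pi x_4,\qquad\overline v(x')=2\int_\T v(x',x_4)\cos2\pi x_4\,dx_4,\\
  (T_0v)(i)=\delta^{-2}\int_{\T^3}(\psi_i-\psi_o)\,\overline v.
\end{gather*}
The map $T_0$ has the required form, $T_0S_0=I_E$, and $(i)$ holds with $K_1=C$. On $\bigcup_i\Sigma_i(3\delta/4)\times\T$, the only second derivative of $S_0a$ that can be nonzero is $\partial_4^2S_0a$. This is $(ii)$.

Let $v\in Z$. The second derivatives of $\overline v$ are bounded by $2\|v\|$, and
$$\partial_j\overline v(x')=-\frac1\pi\int_\T\partial_j\partial_4v(x',x_4)\sin2\pi x_4\,dx_4=0\quad\text{for a.e. }x'\in\Omega',\quad j=1,2,3.$$
So $\overline v$ equals a constant $\overline v_i$ on each connected set $\Sigma_i(\delta/2)$. Taylor's formula along the gap between $\Sigma_i$ and $\Sigma_j$ gives
$$|\overline v_i-\overline v_j|\leq C\delta^2d(i,j)\|v\|.$$
Since $(T_0v)(i)=\delta^{-2}(\overline v_i-\overline v_o)$, this is $(iii)$ with $K_2=C$. An application of Proposition~\ref{Prop:transf} finishes the proof.
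\end{proof}

\begin{thebibliography}{99}

\bibitem{ANN} A. Andoni, A. Naor and O. Neiman, \emph{Snowflake universality of Wasserstein spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 657--700; arXiv:1509.08677.

\bibitem{Bou83} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. 21 (1983), 163--168.

\bibitem{Bou84} J. Bourgain, \emph{New Banach space properties of the disc algebra and $H^\infty$}, Acta Math. 152 (1984), 1--48.

\bibitem{BouDP} J. Bourgain, \emph{The Dunford--Pettis property for the ball-algebras, the polydisc-algebras and the Sobolev spaces}, Studia Math. 77 (1984), 245--253.

\bibitem{Bou86} J. Bourgain, \emph{The metrical interpretation of superreflexivity in Banach spaces}, Israel J. Math. 56 (1986), 222--230.

\bibitem{CCD} L. Candido, M. C\'uth and M. Doucha, \emph{Isomorphisms between spaces of Lipschitz functions}, J. Funct. Anal. 277 (2019), 2697--2727; arXiv:1809.09957.

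\bibitem{CH} A. J. Castro and T. P. Hyt\"onen, \emph{Bounds for partial derivatives: necessity of UMD and sharp constants}, Math. Z. 282 (2016), 635--650.

\bibitem{DO} J. A. De Loera and S. Onn, \emph{All linear and integer programs are slim 3-way transportation programs}, SIAM J. Optim. 17 (2006), 806--821.

\bibitem{Enf} P. Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. 130 (1973), 309--317.

\bibitem{GG} L. C. Garc\'ia-Lirola and G. Grelier, \emph{Lipschitz-free spaces, ultraproducts, and finite representability of metric spaces}, arXiv:2207.06108.

\bibitem{GGP} R. J. Gardner, P. Gritzmann and D. Prangenberg, \emph{On the computational complexity of reconstructing lattice sets from their X-rays}, Discrete Math. 202 (1999), 45--71.

\bibitem{GMS} S. Geiss, S. Montgomery-Smith and E. Saksman, \emph{On singular integral and martingale transforms}, Trans. Amer. Math. Soc. 362 (2010), 553--575.

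\bibitem{Hen} G. M. Henkin, \emph{Absence of a uniform homeomorphism between spaces of smooth functions of one and of $n$ variables ($n\geq2$)}, Mat. Sb. 74 (1967), 595--607.

\bibitem{Joh} W. B. Johnson, \emph{A complementary universal conjugate Banach space and its relation to the approximation problem}, Israel J. Math. 13 (1972), 301--310.

\bibitem{Kis} S. V. Kislyakov, \emph{Sobolev imbedding operators and the nonisomorphism of certain Banach spaces}, Funktsional. Anal. i Prilozhen. 9 (1975), no. 4, 22--27.

\bibitem{KMS} S. V. Kislyakov, D. V. Maksimov and D. M. Stolyarov, \emph{Differential expressions with mixed homogeneity and spaces of smooth functions they generate}, arXiv:1209.2078.

\bibitem{Lin} J. Lindenstrauss, \emph{On nonlinear projections in Banach spaces}, Michigan Math. J. 11 (1964), 263--287.

\bibitem{Pel} A. Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960), 209--228.

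\bibitem{PW} A. Pe{\l}czy\'nski and M. Wojciechowski, \emph{Sobolev spaces}, in: Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, Amsterdam, 2003, 1361--1423.

\bibitem{Ste} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, Princeton, 1970.

\bibitem{Tse} A. Tselishchev, \emph{Absence of local unconditional structure in spaces of smooth functions on the two-dimensional torus}, Zap. Nauchn. Sem. POMI 491 (2020), 153--172.

\end{thebibliography}

\end{document}
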